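\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\Gen}{\mathcal{G}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\polylog}{polylog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Noisy Conjunctions Are Hard to Learn\\ by Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study agnostic learning of conjunctions when the hypothesis may be built from polynomial threshold functions (PTFs). We show that for all constants $d$, $\ell$ and $\epsilon>0$, given examples of which a conjunction classifies a $1-\epsilon$ fraction correctly, it is NP-hard to find a Boolean function of $\ell$ degree-$d$ PTFs that classifies a $1/2+\epsilon$ fraction correctly. This was known for $d=1$, and for a single PTF when the target is a halfspace over the reals.

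The reduction has good quantitative behaviour. Unless NP has randomized quasi-polynomial time algorithms, on $N$ variables:
\begin{itemize}
\item For constant degree, the problem remains hard when both $\ell$ and $1/\epsilon$ are $2^{(\log N)^{\gamma}}$, for any $\gamma<1$.
\item It remains hard for degree $(\log N)^{\beta}$, for any $\beta<1/4$.
\item The same hypotheses cannot weakly learn DNF formulas with $\log N$ terms, even without noise.
\end{itemize}
\end{abstract}

\section{Introduction}

In the problem of \emph{agnostically learning conjunctions}, we are given labelled examples $(x,b)\in\{0,1\}^N\times\{0,1\}$, with the promise that some conjunction of literals predicts $b$ from $x$ on a $1-\epsilon$ fraction of them. We want a hypothesis that also predicts well. The \emph{accuracy} of a hypothesis $h$ is the probability that $h(x)=b$. A constant function always has accuracy at least $1/2$, and an algorithm learns \emph{weakly} if it does noticeably better.

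Without noise, conjunctions are easy to learn \cite{Val84}. With noise \cite{KSS94}, no efficient weak learner is known. The standard subexponential algorithm is the polynomial regression of Kalai et al.~\cite{KKMS08}. Its output is a \emph{polynomial threshold function} (PTF), that is, the sign of a real polynomial, of degree $O(\sqrt N)$ for constant $\epsilon$. It is natural to ask whether PTFs of much lower degree would suffice if they were found by a cleverer algorithm.

There are barriers to proving NP-hardness against arbitrary hypotheses \cite{ABX08}, so research has proceeded by enlarging the hypothesis class. Feldman et al.~\cite{FGKP09} showed that accuracy $1/2+\epsilon$ is NP-hard to achieve with a conjunction. Khot and Saket \cite{KS08} extended this to CNF formulas of constant width. Feldman, Guruswami, Raghavendra and Wu \cite{FGRW12} extended it to halfspaces, and Ghoshal and Saket \cite{GS21} to all Boolean functions of constantly many halfspaces.

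For PTFs of higher degree, hardness has been known only for richer targets. Building on the hardness of learning halfspaces by halfspaces \cite{FGKP09,GR09}, Diakonikolas et al.~\cite{DOSW11} showed that noisy halfspaces over $\R^N$ are NP-hard to learn weakly by PTFs of degree $2$. Under the Unique Games Conjecture, they also showed that noisy degree-$d$ PTFs are hard to learn by degree-$d$ PTFs. Bhattacharyya, Ghoshal and Saket \cite{BGS18} proved NP-hardness for noisy halfspaces over $\R^N$ against PTFs of every constant degree. To our knowledge, the case of a conjunction target and a PTF hypothesis has remained open, even for degree $2$.

\subsection{Our contributions}

Let $\Hyp(d,\ell)$ be the class of functions $G(f_1,\dots,f_\ell)$, where $G:\{0,1\}^\ell\to\{0,1\}$ is arbitrary and each $f_i$ is a PTF of degree at most $d$. We prove the following.

\begin{theorem}\label{thm:np}
For all integers $d,\ell\ge1$ and every $\epsilon\in(0,1/2)$, it is NP-hard to distinguish the following two cases for a given multiset of labelled examples from $\{0,1\}^N\times\{0,1\}$.
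\begin{itemize}
\item Some conjunction has accuracy at least $1-\epsilon$, and is correct on every example labelled $0$.
\item Every function in $\Hyp(d,\ell)$ has accuracy at most $1/2+\epsilon$.
\end{itemize}
\end{theorem}

A conjunction is a halfspace, and a CNF formula of width $d$ is a degree-$d$ PTF. So Theorem~\ref{thm:np} contains the constant-gap hardness statements listed above, and it does not use the Unique Games Conjecture.

We can also let the parameters grow. In the next two theorems, a \emph{learner} draws independent examples from a distribution. It outputs a member of $\Hyp(d,\ell)$, written as $\ell$ polynomials and a circuit for $G$, and it must succeed with probability at least $2/3$. Logarithms are to base $2$.

\begin{theorem}\label{thm:quasi}
Fix $a\ge1$, $\beta\ge0$ and $\gamma>0$ with $3\beta+\max(\beta,\gamma)<1$, and let
$$
d=\lfloor a(\log N)^\beta\rfloor,\qquad \epsilon=2^{-(\log N)^\gamma},\qquad \ell=\lfloor1/\epsilon\rfloor .
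$$
Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\polylog n})$, no learner running in time $2^{\polylog N}$ achieves accuracy $1/2+\epsilon$ on all distributions on which some conjunction has accuracy at least $1-\epsilon$.
\end{theorem}

The choices $\beta=0$, $\gamma<1$ and $\beta=\gamma<1/4$ give the first two statements in the abstract. With several conjunctions in the target, the noise can be removed.

\begin{theorem}\label{thm:dnf}
With the parameters and the assumption of Theorem~\ref{thm:quasi}, no polynomial-time learner achieves accuracy $1/2+\epsilon$ on all distributions whose labels are given exactly by a DNF formula with at most $\log N$ terms.
\end{theorem}

\subsection{Related work}

It is instructive to compare our proof with that of \cite{FGRW12}. There, positive and negative examples are built from two distributions with matching low moments, and an invariance principle shows that a halfspace which separates them has influential coordinates. These are decoded into a labelling of a Label Cover instance. The difficulty in higher degree is that a monomial can involve several vertices. It can use some of its variables to identify the constraint being tested, and then choose labels that suit this constraint.

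We do not match moments. It is convenient to describe the construction for disjunctions. A negative example consists of \emph{noise}, generated from many independent constraints, each repeated in many copies of the variables. A positive example is a negative example together with one copy of a \emph{signal}, which is independent of the noise. We show that a polynomial of low degree is almost never sensitive to one further copy of fresh noise. So the monomials to which it is sensitive must occur in the signal but not in fresh noise, and such monomials yield a good labelling. Since the noise is fixed before the decoding takes place, it does not matter what the polynomial has learnt from it.

Several ingredients come from earlier work. Our encoding of labels by sets is of the kind that is standard in reductions from Label Cover to covering and learning problems; see for instance \cite{KS08}. Lemma~\ref{lem:cover} is a monotone form of the hardness result of \cite{KS08} for bounded-width formulas, for which we give a direct proof. Switching whole blocks of variables at random goes back to Peres \cite{Per04}, and comparing the derivative of a polynomial with its value is an idea of Kane \cite{Kan14}. Lemma~\ref{lem:derivative} is close to the block restriction lemma of Kabanets, Kane and Lu \cite{KKL17}. We prove it by the regularity argument of \cite{DHK10,DSTW10,MZ13}.

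Finally, learning halfspaces, DNF formulas and conjunctions is known to be hard for arbitrary hypotheses, in various parameter ranges, under average-case assumptions on random constraint satisfaction problems \cite{Dan16,DS16}. Our results use only worst-case assumptions.

\section{Definitions}

\subsection{Label Cover}

A Label Cover instance $X$ consists of a simple biregular bipartite graph with sides $U$ and $V$, and a map $\pi_{uv}:[R]\to[R']$ for each edge $uv$. A labelling $\sigma$ assigns an element of $[R]$ to each $u\in U$ and an element of $[R']$ to each $v\in V$. It satisfies the edge $uv$ if $\pi_{uv}(\sigma(u))=\sigma(v)$. We write $\Opt(X)$ for the largest fraction of edges satisfied by a labelling.

We use the following consequence of the PCP Theorem and parallel repetition.

\begin{theorem}[\cite{AS98,ALMSS98,Raz98,Fei98}]\label{thm:lc}
There is a constant $c_0>0$ with the following property. Given a 3SAT formula of size $n$ and an integer $k\ge1$, one can construct in time $n^{O(k)}$ a Label Cover instance $X$ with $R=7^k$, $R'=2^k$ and all degrees at most $5^k$, such that $\Opt(X)=1$ if the formula is satisfiable and $\Opt(X)\le2^{-c_0k}$ otherwise.
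\end{theorem}

\subsection{Polynomials and influences}

All polynomials are real and multilinear, in variables taking the values $0$ and $1$. We write $f(y)=\sum_Sf_S\prod_{i\in S}y_i$ and call the numbers $f_S$ the \emph{coefficients} of $f$. The PTF of $f$ is the indicator of $f>0$. The function $\sgn$ takes the values $-1,0,1$.

The derivative $D_if$ is the value of $f$ with $y_i=1$ minus its value with $y_i=0$. Under the uniform distribution, the \emph{influence} of $i$ is $\Inf_i(f)=\frac14\E[(D_if)^2]$. If $f$ has degree at most $d$, then
\begin{equation}\label{eq:inf}
\Var f\le\sum_i\Inf_i(f)\le d\Var f .
\end{equation}

We need three standard facts. The first is hypercontractivity \cite[Theorem 10.21]{OD14}: if $f$ has degree at most $d$ and its variables are independent bits, each taking both values with probability at least $\lambda$, then
\begin{equation}\label{eq:hyper}
\E[f^4]\le(9/\lambda)^d\,\E[f^2]^2 .
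\end{equation}
The second is the Paley--Zygmund inequality: if $Y\ge0$ and $\E[Y^2]\le H\E[Y]^2$, then
\begin{equation}\label{eq:pz}
\Pr\bigl[Y\ge\E[Y]/2\bigr]\ge\frac1{4H}.
\end{equation}
The third combines the invariance principle with Gaussian anti-concentration.

\begin{theorem}[{\cite[Theorem 2.1]{MOO10} and \cite{CW01}}]\label{thm:anti}
There is a constant $A_0\ge1$ such that the following holds under the uniform distribution. If $f$ has degree at most $d$, $\Var f>0$, and $\Inf_i(f)\le\tau\Var f$ for all $i$, then for every $\alpha>0$,
$$
\Pr\bigl[|f|\le\alpha\sqrt{\Var f}\,\bigr]\le A_0d\,\bigl(\alpha^{1/d}+\tau^{1/(8d)}\bigr).
$$
\end{theorem}

\subsection{Two lemmas on polynomials of low degree}

The first lemma says that changing one random variable out of many rarely changes a polynomial by more than its own value. It makes no assumption on the influences. The proof is in Appendix~\ref{app:derivative}.

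\begin{lemma}\label{lem:derivative}
There is a constant $A_1$ such that the following holds for all $d\ge1$, $\delta\in(0,1/2]$ and $T\ge(d/\delta)^{A_1d}$. If $F$ is a polynomial of degree at most $d$ on $\{0,1\}^T$, then for independent uniform $s\in\{0,1\}^T$ and $j\in[T]$,
$$
\Pr\bigl[|D_jF(s)|>|F(s)|\bigr]\le4\delta .
$$
\end{lemma}

The second lemma bounds the coefficients of a polynomial in terms of its typical values. No single product distribution can do this independently of the number of variables, so we use a mixture.

\begin{definition}
To draw a bit string from $\nu_d$, choose $\theta$ uniformly from $\{\frac1{d+2},\dots,\frac{d+1}{d+2}\}$, and then set each bit to $1$ independently with probability $\theta$. We put $\kappa=\kappa(d)=(9(d+2))^{d+1}$.
\end{definition}

\begin{lemma}\label{lem:coeff}
Let $f$ have degree at most $d$, in any number of variables, and let $t\ge0$. If $\Pr_{y\sim\nu_d}[|f(y)|>t]<1/\kappa$, then $\sum_Sf_S^2\le\kappa t^2$.
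\end{lemma}

\begin{proof}
Fix one of the $d+1$ values of $\theta$, and let $H=(9(d+2))^d$. Conditioned on $\theta$, the probability that $|f|>t$ is less than $(d+1)/\kappa\le1/(4H)$. By \eqref{eq:hyper} and \eqref{eq:pz}, applied to $Y=f^2$, this forces $\E_\theta[f^2]\le2t^2$.

Expand $f$ around $\theta$ as
$$
f(y)=\sum_Sf_S(\theta)\prod_{i\in S}(y_i-\theta),\qquad f_S(\theta)=\sum_{S'\supseteq S}f_{S'}\,\theta^{|S'|-|S|}.
$$
The products are orthogonal, with squared norms $(\theta(1-\theta))^{|S|}\ge(2d+4)^{-d}$ for $|S|\le d$. Hence $\sum_Sf_S(\theta)^2\le2(2d+4)^dt^2$.

Each $f_S(\theta)$ is a polynomial of degree at most $d$ in $\theta$, with $f_S(0)=f_S$. Its finite difference of order $d+1$ vanishes, so
$$
f_S=\sum_{i=1}^{d+1}(-1)^{i-1}\binom{d+1}{i}f_S\Bigl(\frac i{d+2}\Bigr).
$$
The triangle inequality in $\ell_2$ now gives $\sum_Sf_S^2\le4^{d+1}\cdot2(2d+4)^dt^2\le\kappa t^2$.
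\end{proof}

\section{Main theorem}

All three theorems of the introduction follow from the next one. It is stated for disjunctions, and it produces a negative and a positive example together.

\begin{theorem}\label{thm:main}
There is a constant $A$ with the following property. Let $d\ge1$, let $1/\eta\ge2$ be an integer, and put $Q=d^d/\eta$. For every Label Cover instance $X$ there is a random pair $(x^0,x^1)$ of points in $\{0,1\}^N$, where $N\le|U|\,(QR)^{Ad}$, such that:
\begin{enumerate}
\item[(a)] If $\Opt(X)=1$, there is a disjunction $h$ of variables with $h(x^1)=1$ always and $\Pr[h(x^0)=1]\le\eta$.
\item[(b)] If $\Opt(X)\le Q^{-Ad^2}$, then every polynomial $p$ of degree at most $d$ satisfies $\Pr[\sgn p(x^0)\ne\sgn p(x^1)]\le\eta$.
\end{enumerate}
The pair can be sampled in expected time polynomial in $N$ and the size of $X$.
\end{theorem}

\paragraph{Reduction.}
Choose the parameters
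$$
\delta=\frac\eta{32\kappa},\quad T=\bigl\lceil(d/\delta)^{A_1d}\bigr\rceil,\quad \rho=\frac\eta T,\quad K=2R^d,\quad M=\frac{16\kappa K^2}\eta .
$$
Let $\Omega=U\times[R]$. We use two kinds of random subsets of $\Omega$.

A \emph{signal set} is $B_u=\{u\}\times[R]$, for a uniformly random $u\in U$.

To draw a \emph{noise set}, pick $v\in V$ uniformly, form $Z\subseteq[R']$ by including each label independently with probability $\rho$, and take
$$
W_{v,Z}=\{\,(u,a)\;:\;uv\text{ is an edge and }\pi_{uv}(a)\in Z\,\}.
$$

The variables of the learning problem are indexed by $[T]\times[M]\times\Omega$. We call $\{j\}\times[M]\times\Omega$ the $j$th \emph{band}, and $\{j\}\times\{c\}\times\Omega$ its $c$th \emph{row}. The examples are generated as follows.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{The generator $\Gen(X)$}
\begin{enumerate}
\item Independently for each $j\in[T]$, draw a noise set $W_j=W_{v_j,Z_j}$, a fair bit $s_j$, and a vector $y_j$ that is distributed according to $\nu_d$ on $\{j\}\times[M]\times W_j$ and is zero elsewhere.
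\item Pick $j^*\in[T]$, $c\in[M]$ and $u\in U$ uniformly, and reset $s_{j^*}$ to $0$.
\item Let $x^0=\sum_js_jy_j$.
\item Obtain $x^1$ from $x^0$ by setting the variables in $\{j^*\}\times\{c\}\times B_u$ to $1$.
\end{enumerate}
\end{minipage}}
\end{center}

Note that $x^0$ is zero on band $j^*$. Given $x^0$ and $j^*$, the set $W_{j^*}$ is therefore still distributed as a noise set, and $c$, $u$ and $W_{j^*}$ are independent.

\begin{lemma}[Completeness]\label{lem:complete}
If $\Opt(X)=1$, there is a disjunction $h$ of variables with $h(x^1)=1$ always and $\Pr[h(x^0)=1]\le\eta$.
\end{lemma}

\begin{proof}
Let $\sigma$ satisfy all edges, and let $h$ be the disjunction of the variables $(j,c,(u,\sigma(u)))$ over all $j$, $c$ and $u$. Every signal set contains a pair $(u,\sigma(u))$, so $h(x^1)=1$. The set $W_j$ contains such a pair only if $\sigma(v_j)\in Z_j$, which has probability $\rho$. Hence $\Pr[h(x^0)=1]\le T\rho=\eta$.
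\end{proof}

The soundness of Label Cover is used only in the next lemma. We say that a set \emph{hits} a family $\Fam$ if it contains some member of $\Fam$ as a subset.

\begin{lemma}\label{lem:cover}
Let $r=\lceil\rho^{-d}\ln(4/\eta)\rceil$, and suppose that $\Opt(X)\le\eta/(4rd^2)$. Then for every family $\Fam$ of nonempty subsets of $\Omega$ of size at most $d$,
$$
\Pr[B_u\text{ hits }\Fam]\le\Pr[W_{v,Z}\text{ hits }\Fam]+\eta/2 .
$$
\end{lemma}

\begin{proof}
Call $u$ \emph{good} if $B_u$ hits $\Fam$. For each good $u$, fix a member $\{u\}\times S_u$ of $\Fam$. Let $\mu(v)$ be the fraction of the neighbours of $v$ that are good. By biregularity, $\Pr[B_u\text{ hits }\Fam]=\E_v[\mu(v)]$.

For each $v$, choose a maximal collection of good neighbours $u$ whose sets $\pi_{uv}(S_u)$ are pairwise disjoint. Call $v$ \emph{rich} if this collection has at least $r$ members.

If $v$ is rich, the events $\pi_{uv}(S_u)\subseteq Z$ for the chosen neighbours are independent, and each has probability at least $\rho^d$. If one of them occurs, then $W_{v,Z}$ hits $\Fam$. Since $(1-\rho^d)^r\le\eta/4$, we get
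$$
\Pr[W_{v,Z}\text{ hits }\Fam]\ge\Pr[v\text{ is rich}]-\eta/4 .
$$

If $v$ is not rich, let $\Lambda_v$ be the union of the chosen sets $\pi_{uv}(S_u)$. It has at most $rd$ elements, and by maximality it meets $\pi_{uv}(S_u)$ for every good neighbour $u$. Give each good $u$ a random label from $S_u$, and each non-rich $v$ with $\Lambda_v\neq\emptyset$ a random label from $\Lambda_v$. An edge joining a good vertex to a non-rich vertex is then satisfied with probability at least $1/(rd^2)$. Therefore
$$
\E_v\bigl[\mu(v)\,\mathbf 1_{v\text{ is not rich}}\bigr]\le rd^2\Opt(X)\le\eta/4 .
$$
So $\E_v[\mu(v)]\le\Pr[v\text{ is rich}]+\eta/4$, and the lemma follows.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\Opt(X)\le\eta/(4rd^2)$, with $r$ as in Lemma~\ref{lem:cover}, then every polynomial $p$ of degree at most $d$ satisfies $\Pr[\sgn p(x^0)\ne\sgn p(x^1)]\le\eta$.
\end{lemma}

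\begin{proof}
Given $x^0$ and $j^*$, let $g(y)=p(x^0+y)$, where $y$ ranges over the $0/1$ vectors supported on band $j^*$. This is a polynomial of degree at most $d$ with $g(0)=p(x^0)$. For $S\subseteq\Omega$, write $g_{c,S}$ for its coefficient at the set $\{j^*\}\times\{c\}\times S$. Define
$$
\Fam=\{\,S\subseteq\Omega\;:\;S\ne\emptyset,\ |g_{c,S}|>|p(x^0)|/K\,\}.
$$
This family depends only on $(x^0,j^*,c)$, and its members have size at most $d$. We show in turn that the missing band of noise has a bounded effect on $p$, that $W_{j^*}$ rarely hits $\Fam$, and that the signal rarely changes the sign of $p$.

\emph{Step 1: one band of noise.}
Condition on $y_1,\dots,y_T$, and let $F(s)=p(\sum_js_jy_j)$. This is a polynomial of degree at most $d$ in $s$. After the reset, $(s,j^*)$ is distributed as a uniform pair $(s,j)$ conditioned on $s_j=0$, an event of probability $1/2$. Moreover $F(s)=p(x^0)$ and $D_{j^*}F(s)=g(y_{j^*})-p(x^0)$. Lemma~\ref{lem:derivative} therefore gives
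\begin{equation}\label{eq:band}
\Pr\bigl[\,|g(y_{j^*})|>2|p(x^0)|\,\bigr]\le8\delta .
\end{equation}

\emph{Step 2: one row of noise.}
Call the triple $(x^0,j^*,W_{j^*})$ \emph{typical} if, conditioned on it, the event in \eqref{eq:band} has probability less than $1/\kappa$. By Markov's inequality, the triple is typical except with probability $8\kappa\delta=\eta/4$.

Conditioned on the triple, $y_{j^*}$ is distributed according to $\nu_d$ on the set $\{j^*\}\times[M]\times W_{j^*}$. Setting the other variables of $g$ to zero does not change the coefficients inside this set. So for a typical triple, Lemma~\ref{lem:coeff} yields
$$
\sum_{c'\in[M]}\ \sum_{\emptyset\ne S\subseteq W_{j^*}}g_{c',S}^2\le4\kappa\,p(x^0)^2 .
$$
It follows that at most $4\kappa K^2$ rows $c'$ have a nonempty $S\subseteq W_{j^*}$ with $|g_{c',S}|>|p(x^0)|/K$. This also holds when $p(x^0)=0$, because then all these coefficients vanish. The row $c$ is uniform and independent of the triple, so
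$$
\Pr[W_{j^*}\text{ hits }\Fam]\le\frac\eta4+\frac{4\kappa K^2}M=\frac\eta2 .
$$

\emph{Step 3: the signal.}
Conditioned on $(x^0,j^*,c)$, the family $\Fam$ is fixed, $W_{j^*}$ is distributed as a noise set, and $B_u$ as a signal set. Applying Lemma~\ref{lem:cover} and averaging, we get
$$
\Pr[B_u\text{ hits }\Fam]\le\eta .
$$
Suppose that $B_u$ does not hit $\Fam$. It has at most $R^d$ nonempty subsets of size at most $d$, so
$$
|p(x^1)-p(x^0)|=\Bigl|\sum_{\emptyset\ne S\subseteq B_u}g_{c,S}\Bigr|\le R^d\cdot\frac{|p(x^0)|}K=\frac{|p(x^0)|}2 .
$$
Hence $\sgn p(x^1)=\sgn p(x^0)$, whether or not $p(x^0)$ is zero.
\end{proof}

It remains to check the sizes of the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All implied constants here are absolute. Since $Q\ge\max(2,d^d)$, we have $\kappa\le Q^{O(1)}$. Hence
$$
T\le Q^{O(d)},\qquad M\le Q^{O(1)}R^{2d},\qquad r\le Q^{O(d^2)} .
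$$
For a large enough $A$, it follows that $N=TM|U|R\le|U|(QR)^{Ad}$ and $Q^{-Ad^2}\le\eta/(4rd^2)$. Parts (a) and (b) are then Lemmas~\ref{lem:complete} and~\ref{lem:sound}. The running time is clear from the description of $\Gen(X)$.
\end{proof}

\section{Hardness of learning}

A random pair $(x^0,x^1)$ defines a distribution on labelled examples: choose a fair bit $b$ and output $(x^b,b)$. On this distribution, every hypothesis $f$ has accuracy at most $\frac12+\frac12\Pr[f(x^0)\ne f(x^1)]$. A union bound over the $\ell$ polynomials then gives the following for the pair of Theorem~\ref{thm:main}.
\begin{itemize}
\item In case (a), some disjunction has accuracy at least $1-\eta/2$ and is correct on all examples labelled $1$.
\item In case (b), every function in $\Hyp(d,\ell)$ has accuracy at most $1/2+\ell\eta/2$.
\end{itemize}
Complementing all labels turns the disjunction into a conjunction of negated variables, and $\Hyp(d,\ell)$ is closed under complement. We do this from now on.

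\subsection{Theorem~\ref{thm:np}}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Let $\eta=1/\lceil\ell/\epsilon\rceil$, and apply Theorem~\ref{thm:lc} with a constant $k$ such that $2^{-c_0k}\le Q^{-Ad^2}$. Then $R$, $T$, $M$ and the degrees of $X$ are constants.

The generator picks $T+1$ uniformly random vertices. Apart from this, it makes a bounded number of choices, each with a fixed rational distribution on a bounded range. By listing all outcomes with suitable multiplicities, we obtain in deterministic polynomial time a multiset of examples with exactly the distribution of $(x^b,1-b)$. The two cases above are the two cases of the theorem.
\end{proof}

\subsection{Theorems~\ref{thm:quasi} and~\ref{thm:dnf}}

Both proofs use the same parameters. Let $\omega=3\beta+\max(\beta,\gamma)<1$, and fix a constant $C>1/(1-\omega)$. Given a formula of size $n$, put
$$
L=\lceil(\log n)^C\rceil,\quad d=\lfloor aL^\beta\rfloor,\quad \epsilon=2^{-L^\gamma},\quad \ell=\lfloor1/\epsilon\rfloor,\quad \eta=1/\lceil L\epsilon^{-2}\rceil .
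$$
Then $\log Q=O(L^{\max(\beta,\gamma)}\log L)$. Apply Theorem~\ref{thm:lc} with $k=\lceil Ad^2(\log Q)/c_0\rceil$, and then Theorem~\ref{thm:main}. The resulting number $N_0$ of variables satisfies
$$
\log N_0=O\bigl(k\log n+d(k+\log Q)\bigr)=O\bigl(L^\omega\log L\log n\bigr)=o(L).
$$
So $LN_0\le2^L$ for large $n$. In both proofs we add variables that are always zero until there are exactly $N=2^L$. Then $d$, $\epsilon$ and $\ell$ have the values stated in the theorems, and $N=2^{\polylog n}$.

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Suppose that the learner exists. Run it on the distribution of $(x^b,1-b)$, stopping it if it exceeds its time bound, and reject if the output is not a hypothesis of the required form.

If the formula is satisfiable, some conjunction has accuracy at least $1-\epsilon$. So with probability at least $2/3$ the output has accuracy at least $1/2+\epsilon$. If the formula is unsatisfiable, every possible output has accuracy at most $1/2+\ell\eta/2\le1/2+\epsilon/2$. We can tell these cases apart using $O(\epsilon^{-2})$ fresh examples. After a constant number of repetitions, this decides 3SAT with bounded error in time $2^{\polylog n}$.
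\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
Draw $L$ independent pairs $(x^0_i,x^1_i)$ on disjoint sets of variables. Let $z^b=(x^b_1,\dots,x^b_L)$, and use the examples $(z^b,1-b)$.

Suppose that the formula is satisfiable, and let $h$ be the disjunction from part (a). The function $\phi(z)=\bigvee_{i=1}^L\neg h(x_i)$ is a DNF formula with $L=\log N$ terms. We have $\phi(z^1)=0$ always, and $\phi(z^0)=1$ except with probability $\eta^L=N^{-\omega(1)}$. Thus any polynomial number of our examples is within total variation distance $o(1)$ of the same number of examples labelled exactly by $\phi$. With probability $2/3-o(1)$, the learner outputs a hypothesis whose accuracy on our examples is at least $1/2+\epsilon-\eta^L\ge1/2+3\epsilon/4$.

Suppose that the formula is unsatisfiable. Pass from $z^0$ to $z^1$ by replacing one $x^0_i$ by $x^1_i$ at a time. At each replacement the other parts are independent of $(x_i^0,x_i^1)$, and fixing them leaves a polynomial of degree at most $d$. By part (b), any one polynomial has different signs at $z^0$ and $z^1$ with probability at most $L\eta$. Every function in $\Hyp(d,\ell)$ therefore has accuracy at most $1/2+\ell L\eta/2\le1/2+\epsilon/2$. We conclude as in the previous proof.
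\end{proof}

\section{Discussion}

We have shown that a small amount of one-sided noise makes conjunctions hard to learn weakly by functions of low-degree PTFs. The proof has two separate parts: a statement about monotone formulas of bounded width, which uses Label Cover, and a statement about real polynomials, which holds for any distribution of noise sets.

Several questions remain. The main one concerns the degree. Polynomial regression succeeds at degree $O(\sqrt N)$, and our hardness stops below $(\log N)^{1/4}$. Reaching degree $N^{\Omega(1)}$ appears to need a different construction, since our number of rows is exponential in $d$.

For constant degree, the number $\ell$ of PTFs is limited only by the available soundness of Label Cover. Hardness of Label Cover with polynomial size and polynomially small soundness would give Theorem~\ref{thm:quasi} with $\ell$ and $1/\epsilon$ polynomial in $N$. It would be interesting to obtain this from a standard assumption.

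Finally, Theorem~\ref{thm:dnf} needs a growing number of terms, whereas two terms suffice for $d=1$ \cite{GS21}. A DNF formula with $d$ terms is itself a PTF of degree $d$. We do not know whether, for $d\ge2$, formulas with $d+1$ terms are hard to learn weakly by $\Hyp(d,\ell)$ for every constant $\ell$.

\appendix

\section{Most derivatives are smaller than the value}\label{app:derivative}

We prove Lemma~\ref{lem:derivative}. All variables in this appendix are uniform bits, and all polynomials have degree at most $d$. Put
$$
H=18^d,\quad \alpha=\Bigl(\frac\delta{2A_0d}\Bigr)^d,\quad \tau=\alpha^8,\quad \xi=\frac{\tau^2}{32H^2d^2},\quad m=\Bigl\lceil\frac1\xi\ln\frac{128Hd}\delta\Bigr\rceil .
$$
Call a polynomial $G$ \emph{spread} if $\Pr[|G|<\alpha\sqrt{\Var G}]\le\delta$. Constant polynomials are spread. Each of the following conditions also implies that $G$ is spread.
\begin{enumerate}
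\item[(i)] All influences of $G$ are at most $\tau\Var G$. This is Theorem~\ref{thm:anti}.
\item[(ii)] $\Var G\le\frac\delta4\E[G]^2$. Indeed, by Chebyshev's inequality, with probability at least $1-\delta$ we have $|G|\ge|\E[G]|/2\ge\sqrt{\Var G}$.
\end{enumerate}

\begin{lemma}\label{lem:round}
Every polynomial $G$ has a set of at most $m$ variables such that fixing them at random leaves a spread polynomial with probability at least $1/(8H)$.
\end{lemma}

\begin{proof}
Order the variables so that the influences $I_1\ge I_2\ge\cdots$ are nonincreasing, extend this sequence by zeros, and let $t_k=\sum_{i>k}I_i$. Let $k$ be the least index in $\{0,\dots,m-1\}$ with $I_{k+1}\le\xi t_k$, and let $k=m$ if there is none. Fix the first $k$ variables at random, and call the resulting polynomial $G'$. If $t_k=0$, then $G'$ is constant, so assume that $t_k>0$.

For $i>k$ let $Y_i=\Inf_i(G')$, and let $Y=\sum_{i>k}Y_i$. Then $\E[Y_i]=I_i$. Jensen's inequality and \eqref{eq:hyper}, applied to $D_iG$, give $\E[Y_i^2]\le HI_i^2$. Hence $\E[Y]=t_k$ and, by the triangle inequality, $\E[Y^2]\le Ht_k^2$.

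Suppose first that $k<m$. By \eqref{eq:pz}, $Y\ge t_k/2$ with probability at least $1/(4H)$. Also $\E[\sum_iY_i^2]\le H\xi t_k^2$, so $\sum_iY_i^2\le8H^2\xi t_k^2$ except with probability $1/(8H)$. When both events hold, \eqref{eq:inf} gives
$$
\max_iY_i\le H\sqrt{8\xi}\;t_k\le2Hd\sqrt{8\xi}\,\Var G'=\tau\Var G',
$$
and $G'$ satisfies (i).

Now suppose that $k=m$. Then $t_{i+1}\le(1-\xi)t_i$ for all $i<m$, so
$$
\E[\Var G']\le t_m\le e^{-\xi m}\,d\,\E[G^2]\le\frac\delta{128H}\E[G^2].
$$
By Markov's inequality, $\Var G'\le\frac\delta{16}\E[G^2]$ except with probability $1/(8H)$. The mean $\mu$ of $G'$ is a polynomial of degree at most $d$ in the fixed variables, and
$$
\E[\mu^2]=\E[G^2]-\E[\Var G']\ge\E[G^2]/2 .
$$
By \eqref{eq:hyper} and \eqref{eq:pz}, $\mu^2\ge\E[G^2]/4$ with probability at least $1/(4H)$. When both events hold, $G'$ satisfies (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:derivative}]
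Starting from $F$, repeatedly reveal the bits of $s$ at the variables given by Lemma~\ref{lem:round}. Stop when the restricted polynomial is spread, or after $\lceil8H\ln(1/\delta)\rceil$ rounds. At most $\Delta=m\lceil8H\ln(1/\delta)\rceil$ bits are revealed, and the final polynomial $G$ is spread with probability at least $1-\delta$. Given the revealed bits, the remaining bits are uniform.

If $|D_jF(s)|>|F(s)|$, then one of four events occurs.
\begin{itemize}
\item $G$ is not spread. This has probability at most $\delta$.
\item $G$ is spread, but $|G(s)|<\alpha\sqrt{\Var G}$. This has probability at most $\delta$.
\item Bit $j$ was revealed. This has probability at most $\Delta/T$.
\item Bit $j$ was not revealed, and $|D_jG(s)|>\alpha\sqrt{\Var G}$. By \eqref{eq:inf}, $\sum_j\E[(D_jG)^2]\le4d\Var G$, so this has probability at most $4d/(\alpha^2T)$.
\end{itemize}
Both $\Delta/\delta$ and $4d/(\alpha^2\delta)$ are at most $(d/\delta)^{A_1d}$ for a suitable absolute constant $A_1$. For $T\ge(d/\delta)^{A_1d}$, the four probabilities therefore sum to at most $4\delta$.
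\end{proof}

\end{document}
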